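\documentclass{amsart}
\usepackage[a4paper, margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sL}{\mathsf{L}}
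\newcommand{\sT}{\mathsf{T}}
\newcommand{\rsc}{\mathrm{sc}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\Aa}{\mathrm{a}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Res}{Res}
\subjclass[2020]{22E50}
\begin{document}
\title[The formal degree conjecture for tame groups]{On the formal degree conjecture for discrete series representations of tame $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $G$ be a tamely ramified reductive group over a non-archimedean local field whose residue characteristic does not divide the order of the Weyl group. We parametrize all discrete series representations of $G$ by enhanced discrete $L$-parameters, and prove the formal degree conjecture for this parametrization. Ohara proved the conjecture for non-singular supercuspidal representations. To remove the words ``non-singular'' and ``supercuspidal'' we reduce to unipotent representations. The main task is to compare the $2$-cocycles that arise on the two sides, and we do this with a Coxeter torus.
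\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a connected reductive group over a non-archimedean local field $F$ of residue characteristic $p$. An irreducible representation $\pi$ of $G(F)$ that is square-integrable up to twist has a \emph{formal degree} $d(\pi)$, its mass for the Plancherel measure. The local Langlands correspondence should attach to $\pi$ a discrete $L$-parameter $\varphi$ and an irreducible representation $\rho$ of a finite group $S_\varphi^{\rsc}$. Hiraga, Ichino and Ikeda \cite{HII} conjectured that
\[d(\pi)=\frac{\dim\rho}{\lvert S_\varphi^\natural\rvert}\,\abs{\gamma(0,\Ad\circ\varphi,\psi)}.\]

This formula has a meaning only after a parametrization is fixed, so it has been proved for one class of representations at a time. For unipotent representations it is due to Feng, Opdam and Solleveld \cite{FOS,So23b}. Schwein \cite{Sch} proved it for regular supercuspidal representations, and Ohara \cite{Oh23} for Kaletha's non-singular ones \cite{Kal}. Ricci \cite{Ric} treated the principal series of quasi-split groups, and Fujii \cite{Fuj} the depth-zero supercuspidal representations of some simple adjoint groups. For classical groups and $G_2$, see \cite{BP,Tak} and the references there. Parametrizations have also been constructed by Solleveld and Xu \cite{SX} for non-singular depth-zero representations, and by Mishra \cite{Mis1} for tame supercuspidal representations; see also \cite{Mis2}.

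In this paper we assume that $G$ splits over a tame extension and that $p$ does not divide the order of its Weyl group. We treat \emph{all} discrete series representations of $G(F)$. We construct a bijection between them and the enhanced discrete $L$-parameters, and prove the formula with its exact constant (Theorem~\ref{main}). The restriction of $\varphi$ to inertia is read from a type contained in $\pi$. The rest of $\varphi$ comes from Lusztig's classification of unipotent representations.

The work of Dat and Fintzen \cite{DF} and of Adler, Fintzen, Mishra and Ohara \cite{AFMO2} reduces the problem to depth zero. There the Hecke algebra of a type is the product of an affine Hecke algebra and a twisted group algebra \cite{Mo93,AFMO1}. The first factor is that of a unipotent type \cite{Oh25}. The $2$-cocycle in the second can be non-trivial \cite{AFO}. It affects $d(\pi)$, just as a $2$-cocycle on the Galois side affects $\dim\rho$. For non-singular supercuspidal representations Kaletha matched the two cocycles, and this is what \cite{Oh23} uses. We have to match them in general.

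Our tool is a Coxeter torus $S$, the centralizer of an affine generic element in the sense of \cite{GR,RY}. The group $S(F)$ acts on the reductive quotients of parahoric subgroups by pinned automorphisms. (Pinned actions on these quotients also underlie \cite{Mis1}.) With a theorem of Cabanes and Sp\"ath, this trivializes the cocycle on the automorphic side. The dual torus $\wh S$ is the centralizer of a cyclic element in the dual Lie algebra, and it does the same on the Galois side. The two trivializations fit together because they come from one torus.

We do not prove everything one could ask for. The bijection depends on choices, and we prove neither stability nor endoscopic character identities for it. We have not compared it element by element with the correspondences of \cite{Kal,SX,Mis1}. We say nothing when $p$ divides the order of the Weyl group, although \cite{Oh23} allows some such primes.

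The paper is organized as follows. Section~\ref{secfdc} states the conjecture and the theorem. Section~\ref{secdepth} reduces to depth zero, and Section~\ref{secstd} to a special class of groups. Section~\ref{seccox} introduces the Coxeter torus and describes tame $L$-parameters. Section~\ref{seckey} contains a lemma on finite groups. In Section~\ref{secunip} we put the unipotent correspondence in an equivariant form. We compute formal degrees in Section~\ref{secfd} and compare the two sides in Section~\ref{seccomp}.

\section{Notation and assumptions}
Let $k$ be the residue field of $F$, $q=\abs{k}$, and $F^u$ the maximal unramified extension of $F$. We write $\Gamma_F\supset W_F\supset I_F\supset P_F$ for the Galois, Weil, inertia and wild inertia groups. Fix an arithmetic Frobenius $\sigma$ and a generator $\tau$ of $I_F/P_F$, so that $\sigma\tau\sigma^{-1}=\tau^q$. Class field theory is normalized so that $\sigma$ corresponds to a uniformizer. The additive character $\psi$ has level zero.

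Throughout, $G$ splits over a tame extension, and $p$ does not divide the order of its absolute Weyl group $W$. The conjecture is known for tori \cite{HII}, so we may assume that $p$ is odd. Let $A$ be the maximal split central torus of $G$ and $G^{\Aa}=G/A$. The subscripts $\der$, $\rsc$, $\ad$, $\ab$ have their usual meaning, and $\wh G_{\rsc}$ is the simply connected cover of $(\wh G)_{\der}$. For $x$ in the reduced building, $G(F)_x\supset G(F)_{x,0}\supset G(F)_{x,0+}$ are the stabilizer, the parahoric subgroup and its pro-$p$ radical, and $\sG_x$ is the connected reductive quotient.

We express Clifford theory through semisimple $\C$-linear categories. Suppose that a group $\cO$ acts on such a category $\cM$. A simple object $\delta$ has a stabilizer $\cO_\delta$ and a \emph{class} in $H^2(\cO_\delta,\C^\times)$, the obstruction to making $\delta$ equivariant under $\cO_\delta$. If $\cO_\delta$ is abelian, the class gives a \emph{commutator pairing} on it. An equivariant bijection between the simple objects of two categories lifts to an equivariant equivalence if and only if it preserves the classes. We write $\cM^\cO$ for the category of semisimple equivariant objects, which may be supported on infinite orbits. If $\cO$ is finite abelian, its dual $\cO^\vee$ acts on $\cM^\cO$, and there is a canonical $\cO$-equivariant equivalence $(\cM^\cO)^{\cO^\vee}\simeq\cM$. Functions denoted by $d$ are extended additively from simple objects.

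\section{The formal degree conjecture}\label{secfdc}
Let $\Irr^2(G)$ be the set of essentially square-integrable irreducible representations of $G(F)$. Formal degrees are taken for the measure on $G(F)/A(F)$ in the corrected form of \cite{HII}. For tame groups it is characterized by
\begin{equation}\label{vol}
\vol\bigl(G^{\Aa}(F)_{x,0+}\bigr)=q^{-(\dim G^{\Aa}+\dim\sG^{\Aa}_x)/2};
\end{equation}
see \cite{Sch}. Let $(K,\varrho)$ be a type with Hecke algebra $\cH$, equipped with its involution and with its trace normalized to be $1$ at the identity. Discrete series representations correspond to discrete series modules, and
\begin{equation}\label{bhk}
d(\pi)=\frac{\dim\varrho}{\vol(KA(F)/A(F))}\,d_\cH(\Hom_K(\varrho,\pi)),
\end{equation}
where $d_\cH$ is the formal degree modulo the central lattice $X_*(A)$ \cite{BHK}.

For a discrete parameter $\varphi\colon W_F\times\mathrm{SL}_2(\C)\to{}^LG$, let $S_\varphi$ be its centralizer in $\wh G$. Put $S_\varphi^\natural=S_\varphi\cap\wh{G^{\Aa}}$, and let $S_\varphi^{\rsc}$ be the preimage of $S_\varphi/Z(\wh G)^{\Gamma_F}$ in $\wh G_{\rsc}$. Both groups are finite. Fix a character $\zeta_G$ of $Z(\wh G_{\rsc})$ whose restriction to the $\Gamma_F$-invariants is the Kottwitz invariant of the inner form $G$. The choice is immaterial \cite{Art}. Let $\Phi^2(G)$ be the set of conjugacy classes of pairs $(\varphi,\rho)$, where $\varphi$ is discrete and $\rho\in\Irr(S_\varphi^{\rsc})$ lies over $\zeta_G$. Put
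\[d(\varphi,\rho)=\frac{\dim\rho}{\lvert S_\varphi^\natural\rvert}\,\abs{\gamma(0,\Ad\circ\varphi,\psi)},\]
where $\Ad$ acts on $\wh{\mathfrak g}/\wh{\mathfrak z}^{\,\Gamma_F}$.

\begin{conjecture}[{\cite[Conjecture~1.4]{HII}}]
If $\pi$ corresponds to $(\varphi,\rho)$, then $d(\pi)=d(\varphi,\rho)$.
\end{conjecture}

Let $T$ be the centralizer of a maximal $F^u$-split torus, and $\sT$ its reductive quotient. Then $\Hom(X_*(\sT),\C^\times)=\wh T_\tau$, and $\wh T_\tau/W^\tau$ is the set of semisimple classes in $\wh G\tau$. If $\pi$ is irreducible of depth zero, the geometric Lusztig series that occur in the spaces $\pi^{G(F)_{x,0+}}$ are labelled by elements $\theta\in\wh T_\tau$ in a single $W^\tau$-orbit. We normalize these labels by the local Langlands correspondence for tori. The resulting class in $\wh G\tau$ is the \emph{inertial class} of $\pi$. A parameter is \emph{tame} if it is trivial on $P_F$, and its inertial class is then the class of $\varphi(\tau)$.

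\begin{theorem}\label{main}
There is a bijection $\Irr^2(G)\to\Phi^2(G)$, $\pi\mapsto(\varphi_\pi,\rho_\pi)$, with the following properties.
\begin{enumerate}
\item $d(\pi)=d(\varphi_\pi,\rho_\pi)$ for every $\pi$.
\item It matches depth-zero representations with tame parameters, and preserves their inertial classes.
\item If $\pi$ lies in the factor $\Rep^{\phi,I}$ of Proposition~\ref{DF}, then $\varphi_\pi\restriction_{P_F}=\phi$. More precisely, $\varphi_\pi=\varphi_{\pi^0}\cdot\varphi_0$, where $\pi^0$ is the corresponding depth-zero representation of $G^0_I(F)$.
\end{enumerate}
\end{theorem}

We will use twice the following standard fact. If a self-dual representation $U$ of $W_F\times\mathrm{SL}_2(\C)$ has no $I_F$-invariants, then its $L$-factor is $1$ and
\begin{equation}\label{cond}
\abs{\gamma(0,U,\psi)}=q^{a(U)/2},
\end{equation}
where $a(U)$ is the Artin conductor.

\section{Reduction to depth zero}\label{secdepth}
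Let $\phi$ be the restriction to $P_F$ of a relevant $L$-parameter of $G$. Its centralizer $\wh G^0$ is a Levi subgroup of $\wh G$ with a tame outer action of $W_F$. Let $G^0$ be the dual quasi-split group, and let $X_\phi$ be the kernel of
$X^*(Z(\wh G^0)^{\Gamma_F})_{\mathrm{tors}}\to X^*(Z(\wh G)^{\Gamma_F})_{\mathrm{tors}}$.

\begin{proposition}[\cite{DF,AFMO2}]\label{DF}
\begin{enumerate}
\item There is an extension $\varphi_0$ of $\phi$ to $W_F$ that preserves a pinning of $\wh G^0$. The map $\varphi^0\mapsto\varphi^0\cdot\varphi_0$ identifies the tame parameters of $G^0$ with the parameters of $G$ extending $\phi$, and preserves centralizers.
\item $\Rep(G(F))=\prod_{\phi,I}\Rep^{\phi,I}$, where $I$ runs over an $X_\phi$-torsor. Each $I$ determines a twisted Levi subgroup $G^0_I\subset G$, which is an inner form of $G^0$, and $G^0_{\alpha I}$ is the pure inner twist of $G^0_I$ by $\alpha\in X_\phi$.
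\item The Bernstein blocks of $\Rep^{\phi,I}$ are in bijection with the depth-zero blocks of $G^0_I(F)$. Corresponding blocks have a depth-zero type $(K^0,\varrho^0)$ and a Kim--Yu type $(K,\kappa\otimes\varrho^0)$, whose Hecke algebras are isomorphic by a map that preserves supports and involutions.
\end{enumerate}
\end{proposition}

In (3), $K=K^0G^1(F)_{x,r_0/2}\cdots G^l(F)_{x,r_{l-1}/2}$ for a twisted Levi sequence $G^0_I\subset G^1\subset\dots\subset G^l=G$, and $\kappa$ is the twisted Heisenberg--Weil representation. The sequence is dual to the centralizers of the images under $\phi$ of the ramification groups, so that $\wh{\mathfrak g}^{i+1}/\wh{\mathfrak g}^i$ has the single break $r_i>0$.

\begin{proposition}\label{reddepth}
If Theorem~\ref{main} holds for the depth-zero representations and the tame parameters of all the groups $G^0_I$, then it holds for $G$.
\end{proposition}
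\begin{proof}
Suppose first that $Z(G^0_I)/Z(G)$ is isotropic. No extension of $\phi$ is discrete, because $Z(\wh G^0)^{\Gamma_F}$ centralizes it. No representation in $\Rep^{\phi,I}$ is square-integrable, because the Hecke algebras contain unitary elements indexed by a lattice of larger rank than $X_*(A)$. So we may assume that $Z(G^0_I)/Z(G)$ is anisotropic.

\emph{Degrees.} This part is Schwein's computation \cite{Sch}. By Proposition~\ref{DF}(3) and \eqref{bhk}, discrete series representations $\pi$ and $\pi^0$ correspond to each other, and $d(\pi)/d(\pi^0)$ is $\dim\kappa$ times a ratio of volumes. Let $n_i=\dim\mathfrak g^{i+1}/\mathfrak g^i$, and let $m_i(s)$ be the $k$-dimension of the Moy--Prasad quotient of depth $s$ of this space at $x$. By \eqref{vol},
\[\log_q\frac{d(\pi)}{d(\pi^0)}=\sum_i\Bigl(\frac{n_i}2+\frac{m_i(0)}2+\sum_{0<s<r_i/2}m_i(s)+\frac{m_i(r_i/2)}2\Bigr).\]
The function $m_i$ is even and $1$-periodic, with sum $n_i$ over a period. By genericity it is also $r_i$-periodic. Hence the last three terms add up to $\frac12\sum_{-r_i/2\le s<r_i/2}m_i(s)=r_in_i/2$. On the other side, $\wh{\mathfrak g}/\wh{\mathfrak g}^0$ has conductor $\sum_i(1+r_i)n_i$, and $S^\natural_\varphi=S^\natural_{\varphi^0}$ for $\varphi=\varphi^0\varphi_0$. By \eqref{cond}, $d(\varphi,\rho)/d(\varphi^0,\rho^0)=d(\pi)/d(\pi^0)$ whenever $\dim\rho=\dim\rho^0$.

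\emph{Enhancements.} Let $\wh L$ be the preimage of $\wh G^0$ in $\wh G_{\rsc}$, and let $\wt Z\subset Z(\wh L)$ be the preimage of $Z(\wh G^0)^{\Gamma_F}/Z(\wh G)^{\Gamma_F}$. The characters $\eta$ of $\wt Z$ extending $\zeta_G$ form an $X_\phi$-torsor. Extend each $\eta$ to $Z(\wh L)$, and let $\zeta_\eta$ be the restriction of this extension to $Z(\wh G^0_{\rsc})$. Since $S_\varphi^{\rsc}Z(\wh L)=S_{\varphi^0}^{\rsc}Z(\wh L)$, the irreducible representations of $S_\varphi^{\rsc}$ over $\eta$ correspond to those of $S_{\varphi^0}^{\rsc}$ over $\zeta_\eta$, with the same dimensions.

It remains to match the $\eta$ with the $I$ so that $\zeta_\eta$ defines the inner form $G^0_I$. Both sets are $X_\phi$-torsors, and $X_\phi$ changes the inner form in the same way on both. So one matching pair suffices. The group $G^0$ embeds as a twisted Levi subgroup in the quasi-split inner form of $G$. Hence the pair $G^0_I\subset G$ is given by a class in $H^1(F,G^0/Z(G))$, that is, by a character of $Z(\wh L)^{\Gamma_F}\subset\wt Z$. This character restricts to the Kottwitz invariants of $G$ and of $G^0_I$. It agrees with $\zeta_G$ on $Z(\wh L)^{\Gamma_F}\cap Z(\wh G_{\rsc})=Z(\wh G_{\rsc})^{\Gamma_F}$, so some $\eta$ extends both.
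\end{proof}

\section{Reduction to standard groups}\label{secstd}
Let $Y(G)$ be the set of discrete parameters modulo conjugation by $Z(\wh G)$. The group $\wh G_{\rsc}$ acts on $Y(G)$ with stabilizers $S_\varphi^{\rsc}$. The group $H^1(W_F,Z(\wh G))$ acts freely, and the two actions commute. Let $\cD^\vee(G)$ be the category of $\wh G_{\rsc}$-equivariant vector bundles on $Y(G)$ that are supported on finitely many orbits and on which $Z(\wh G_{\rsc})$ acts by $\zeta_G$. Its set of simple objects is $\Phi^2(G)$. Let $\cD(G)$ be the category of finite sums of members of $\Irr^2(G)$. If $G_{\der}$ is simply connected, then $H^1(W_F,Z(\wh G))$ is the character group of $G(F)/G_{\der}(F)=G_{\ab}(F)$. It acts on both categories, with finite stabilizers.

We call $G$ \emph{standard} if $G_{\der}$ is simply connected and absolutely almost simple, and $Z(G)$ is an induced torus. The following theorem is proved in Section~\ref{seccomp}.

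\begin{theorem}\label{std}
Let $G$ be standard, and let $\Xi$ be the group of depth-zero characters of $G_{\ab}(F)$. There is a $\Xi$-equivariant bijection from the depth-zero members of $\Irr^2(G)$ to the tame members of $\Phi^2(G)$. It preserves $d$, the inertial classes, and the commutator pairings on stabilizers in $\Xi$.
\end{theorem}

\begin{proposition}\label{redstd}
Theorem~\ref{std} implies Theorem~\ref{main} in depth zero for every $G$.
\end{proposition}
\begin{proof}
In the steps below, $d(\pi)$ and $d(\varphi,\rho)$ get multiplied by constants that depend only on the groups involved. The constants on the two sides agree, since the conjecture holds for the Steinberg representation and the principal parameter \cite[\S3.3]{HII}. We therefore ignore them.

\emph{Step 1.} Let $G$ be standard and $Z=Z(G)$. We may assume that the central character of $\pi$ is the one given by the image of $\varphi_\pi$ in ${}^LZ$. Indeed, the two characters agree on $Z(F)_0$ because inertial classes are preserved, and their ratio is constant on $\Xi$-orbits. As $X_*(Z)_\tau$ is torsion-free, it injects into $\pi_1(G)_\tau$. So the ratio extends to a weakly unramified character of $G(F)$, and we twist the bijection on that orbit by it.

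\emph{Step 2.} For general $G$, write $G_{\rsc}=\prod_i\Res_{F_i/F}G_i$ with $G_i$ absolutely almost simple. Embed $Z(G_i)$ in a tame induced torus $T_i$. Then $G_i^\sharp=(G_i\times T_i)/Z(G_i)$ is standard. Put
\[G^\sharp=\prod_i\Res_{F_i/F}G_i^\sharp,\qquad G_1=G\times_{G_{\ad}}G^\sharp,\qquad \wt G=G^\sharp\times(G_1)_{\ab}.\]
Then $G_1\subset\wt G$, both groups have derived group $G_{\rsc}$, and $G$ is the quotient of $G_1$ by the induced torus $Z(G^\sharp)$. By Shapiro's lemma and the case of tori, Theorem~\ref{std} and Step~1 hold for $\wt G$.

Call a representation \emph{essentially of depth zero} if its pullback to $G_{\rsc}(F)$ has depth zero, and define \emph{essentially tame} parameters in the same way. The order of $Z(G_{\rsc})$ is prime to $p$. So such a representation has depth zero if and only if its central character on the connected center does, and similarly for parameters. In particular, for $\wt G$ these objects are the twists of those in Theorem~\ref{std} by arbitrary characters of $\wt G_{\ab}(F)$. We extend the bijection to them equivariantly.

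\emph{Step 3.} Let $\Xi_1$ be the character group of $\wt G(F)/G_1(F)$. Suppose that $\wt\pi$ corresponds to $(\wt\varphi,\wt\rho)$. They have the same stabilizer in $\Xi_1$, with the same pairing. Let $n$ be the order of its radical, and $m^2n$ the order of the stabilizer.

The endomorphism algebra of $\wt\pi\restriction_{G_1(F)}$ is the twisted group algebra of the stabilizer. So the restriction has $n$ constituents, which are conjugate and have multiplicity $m$. Each has formal degree $d(\wt\pi)/mn$. Every member of $\Irr^2(G_1)$ arises from exactly one $\Xi_1$-orbit.

On the other side, $Y(G_1)=Y(\wt G)/\Xi_1$ by the lifting theorem of \cite{Lab}. If $\varphi$ is the image of $\wt\varphi$, then $S_\varphi^{\rsc}/S_{\wt\varphi}^{\rsc}$ is the stabilizer in $\Xi_1$ of the conjugacy class of $\wt\varphi$. By Clifford theory there are $n$ irreducible representations $\rho$ over $\wt\rho$, and
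\[\frac{\dim\rho}{\lvert S_\varphi^{\rsc}\rvert}=\frac1{mn}\cdot\frac{\dim\wt\rho}{\lvert S_{\wt\varphi}^{\rsc}\rvert}.\]
The ratio $\lvert S_\varphi^\natural\rvert/\lvert S_\varphi^{\rsc}\rvert$ is a constant, and so is the ratio of the two $\gamma$-factors. Thus any matching of the two sets of $n$ elements preserves $d$. We obtain a bijection for $G_1$ that respects characters of the connected center. It therefore matches depth-zero representations with tame parameters.

\emph{Step 4.} Since $Z(G^\sharp)$ is induced, $G(F)=G_1(F)/Z(G^\sharp)(F)$. For the same reason, $\Phi^2(G)$ is the subset of $\Phi^2(G_1)$ where the image of $\varphi$ in ${}^LZ(G^\sharp)$ is trivial. So the bijection restricts to one for $G$. Inertial classes are functorial in all the homomorphisms used, and hence are preserved.
\end{proof}

\section{Coxeter tori and tame $L$-parameters}\label{seccox}
From now on $G$ is standard, and $\tau,\sigma$ act on $\wh G$ through a finite Galois group. A tame parameter is a triple $(t,f,\nu)$, where $t\in\wh G\tau$ has finite order, $f\in\wh G\sigma$ satisfies $ftf^{-1}=t^q$, and $\nu\colon\mathrm{SL}_2(\C)\to\wh G$ commutes with both. The group $(\wh G)_{\der}$ is simply connected, and $(\wh G_{\ab})^\tau$ is connected because $Z(G)$ is induced. By Steinberg's theorem \cite{St}, the centralizer $\wh H=Z_{\wh G}(t)$ is connected. It surjects onto $(\wh G_{\ab})^\tau$.

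Fix a pinning of the quasi-split inner form of $G$, with torus $T$ and normalizer $N$. Over $F^u$ it gives a reduced apartment $\cA$, a special vertex $x_0$, an alcove $C$, affine roots $\Psi$ and simple affine roots $\Delta$. The Iwahori--Weyl group is
\[\wt W=\Lambda\rtimes W^\tau=W_{\aff}\rtimes\Omega,\qquad\Lambda=X_*(T)_\tau,\quad\Omega=X^*(Z(\wh G)^\tau).\]
Extend $\zeta_G$ to a character $\omega$ of $Z(\wh G)$, and write $\omega$ also for its image in $\Omega$. We realize $G$ as the inner form whose Frobenius acts on $\cA$ by $\sigma_G=\omega\sigma$. After twisting by $\omega$, the category $\cD^\vee(G)$ consists of the $\wh G$-equivariant bundles on the set of discrete parameters on which $Z(\wh G)^{\Gamma_F}$ acts by $\omega$. This description is compatible with twisting by central cocycles.

We recall some facts on Kac coordinates and cyclic elements \cite{Ree,RLYG,Spr}. Let $h$ be the twisted Coxeter number of $(G,\tau)$; it is prime to $p$. Let $V$ be the Lie algebra of the maximal compact subgroup of $(\wh T\cap\wh G_{\der})^\tau$. Put $c=\exp(2\pi i\check\rho/h)\tau$, where $\check\rho$ is the half-sum of the positive coroots of $\wh G$.
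\begin{enumerate}
\item[(K1)] The $e^{2\pi i/h}$-eigenspace of $\Ad(c)$ has a basis $e_0,\dots,e_r$ of weight vectors for $\wh T^\tau$. There is a closed alcove $\mathfrak a\subset V$ of an affine Weyl group $W'$, with $0$ in its interior, whose $i$-th wall is where $\exp(v)c$ fixes $e_i$. Each element of finite order in $\wh G_{\der}\tau$ is $\wh G_{\der}$-conjugate to $\exp(v)c$ for a unique $v\in\mathfrak a$. The $e_i$ fixed by $\exp(v)c$ form a pinning of its centralizer.
\item[(K2)] The group $\pi_0(Z_{\wh G_{\ad}}(c))$ has order $\lvert Z(\wh G_{\der})^\tau\rvert$ and acts faithfully on $\mathfrak a$. Its orbits correspond to the classes in $\wh G_{\ad}\tau$. The stabilizer of $v$ is the component group of $Z_{\wh G_{\ad}}(\exp(v)c)$.
\item[(K3)] The element $\sum e_i$ is regular semisimple, and $c$ acts on its centralizer $T'\subset\wh G$ as a twisted Coxeter element. These elements form one $W$-class in $W\tau$. They are elliptic, and $\det(1-c)=\lvert Z(\wh G_{\der})^\tau\rvert$ on the Lie algebra of $T'/Z(\wh G)$.
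\end{enumerate}
Put $\Omega'=(T'/Z(\wh G))^c$. This abelian group permutes the lines $\C e_i$ and fixes $\sum e_i$, so it permutes the $e_i$. It meets $\wh T_{\ad}^\tau$ trivially. By comparing orders, it maps isomorphically to the group in (K2). It also follows that $T'^{\,c}=Z(\wh G)^\tau$.

\begin{lemma}\label{torus}
There is a tame maximal $F$-torus $S\subset G$ with the following properties.
\begin{enumerate}
\item $\tau$ acts on $X^*(S)$ as a twisted Coxeter element. The Kottwitz map $S(F)\to\Omega^\sigma$ is surjective, with kernel $Z(G)(F)_0S(F)_{0+}$.
\item For $x\in\overline C{}^{\,\sigma_G}$, we have $G(F)_x/G(F)_{x,0+}=\sG_x(k)N_x$, where $N_x$ is abelian, meets $\sG_x(k)$ in a central subgroup, and preserves a $k$-pinning of $\sG_x$. Every $\chi\in\Xi$ that is trivial on $S(F)$ is trivial on $N_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x_C\in C$ be the point where all simple affine roots equal $1/h$. The Moy--Prasad quotient of $\mathfrak g(F^u)$ of depth $1/h$ at $x_C$ is the sum of the simple affine root lines. Choose a $\sigma_G$-stable family of non-zero vectors in these lines, an \emph{affine pinning}, and lift their sum to $e\in\mathfrak g(F)$. Over the tame extension of $F^u$ of degree $h$, the point $x_C$ becomes hyperspecial, and a multiple of $e$ reduces to a cyclic element \cite[\S4]{RY}. The reduction is regular semisimple since $p\nmid\abs W$ \cite{RLYG}. So $S=Z_G(e)$ is a tame maximal torus whose apartment contains $x_C$, and $\tau$ acts on it as a twisted Coxeter element. By (K3), $X_*(S)^\tau=X_*(Z(G))^\tau$, and $X_*(S)_\tau=\Omega$ because $T'^{\,c}=Z(\wh G)^\tau$. This gives (1).

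The group $S(F)$ fixes $x_C$ and the affine pinning. Its image in
\[G(F)_{x_C}/G(F)_{x_C,0+}=N(F)_{x_C}/T(F)_{0+}\]
is abelian and surjects onto $\Omega^\sigma$ with central kernel. Let $N_x$ be the stabilizer of $x$ in this image. The affine pinning induces a pinning of $\sG_x$, which $N_x$ preserves. This gives (2).
\end{proof}

By (K3) we may identify $\wh S$ with $T'$ so that $\tau$ acts by $\Ad(c)$. Then $\sigma$ acts by $\Ad(f_c)$ for some $f_c\in\wh G\sigma$ normalizing $T'$. The elements $f_ccf_c^{-1}$ and $c^q$ differ by an element of $T'$. Since $c^q$ is elliptic, we can multiply $f_c$ by an element of $T'$ so that $f_ccf_c^{-1}\in Z(\wh G)c^q$. Then $f_c$ normalizes $\Omega'$ and acts on $V$.

Fix an inertial class that is stable under Frobenius. Represent it by $t=z\exp(v)c$ with $z\in Z(\wh G)$ and $v\in\mathfrak a$, and give $\wh H=Z_{\wh G}(t)$ the pinning of (K1). Let $R\subset\Omega'$ be the stabilizer of $v$, and let $B\subset R$ be the subgroup fixed by $f_c$. Write $\wt R$ and $\wt B$ for their preimages in $T'$. These act on $\wh H$ by pinned automorphisms. For $b\in\wt B$, the formula $\partial b(w)=b\cdot w(b)^{-1}$, computed in $\wh S$, defines a tame cocycle $\partial b\colon W_F\to Z(\wh G)$.

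\begin{proposition}\label{frob}
\begin{enumerate}
\item The map $\partial$ embeds $B$ in $\Xi$, with image trivial on $S(F)$. The stabilizer of the class of $t$ in $\Xi$ is the product of $\partial B$ and the group of weakly unramified characters.
\item There is $f_0\in\wh G\sigma$ that satisfies $f_0tf_0^{-1}=t^q$, preserves the pinning of $\wh H$, and is such that
\[btb^{-1}=\partial b(\tau)\,t,\qquad bf_0b^{-1}=\partial b(\sigma)\,f_0\qquad(b\in\wt B).\]
\end{enumerate}
\end{proposition}
\begin{proof}
(1) A character that stabilizes the class of $t$ is trivial on $Z(G)(F)_0$. By Lemma~\ref{torus}(1), it is uniquely the product of a weakly unramified character and a character trivial on $S(F)$. Characters of the second kind form the kernel of $H^1(W_F,Z(\wh G))\to H^1(W_F,\wh S)$. Since $\wh S^\tau=Z(\wh G)^\tau$, the map $\partial$ identifies this kernel with $\Omega'^{\,\sigma}$. For $b$ over $\Omega'^{\,\sigma}$ we have
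\[\partial b(\tau)\,t=b\,\bigl(z\exp(b^{-1}v)c\bigr)\,b^{-1}.\]
As $\wh H$ surjects onto $(\wh G_{\ab})^\tau$, the element in parentheses is $\wh G$-conjugate to $t$ only if it is $\wh G_{\der}$-conjugate to $t$. By (K1) this happens exactly when $b$ fixes $v$. This proves (1), and also the first formula of (2).

(2) The element $t_1=f_c^{-1}t^qf_c$ is conjugate to $t$. It lies in $Z(\wh G)\exp(v_1)c$, where $v_1=qf_c^{-1}v$ is fixed by $R_1=f_c^{-1}Rf_c$. By folding \cite{St}, the fixed group $W'^{R_1}$ moves $v_1$ to a point $v_2\in\mathfrak a^{R_1}$. This group is generated by the longest elements attached to those $R_1$-orbits of simple reflections that generate finite groups.

Let $n_i\in\wh G_{\der}$ be the Tits element attached to $e_i$. It acts on $\exp(V)c$ as the $i$-th affine reflection. The $n_i$ satisfy the braid relations and are permuted by $\Omega'$. So the longest elements above have lifts that centralize $\wt R_1$. Hence $t_1$ is conjugate under $Z_{\wh G}(\wt R_1)$ to some $t_2\in Z(\wh G)\exp(v_2)c$.

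By (K2), $v_2\in\Omega'v$. Since $\Omega'$ is abelian, $R_1\subset R$, and so $R_1=R$. By (K2) again, an element conjugating $t_2$ to $t$ lies in $\wh H$ times the preimage of $\Omega'$. It can thus be taken in $T'$, which centralizes $\wt R$. We have found $f_0\in Z_{\wh G}(\wt R)f_c$ with $f_0tf_0^{-1}=t^q$.

This $f_0$ normalizes $\wh H$ and $\wt R$, so it carries the given pinning to another $R$-stable pinning. The two pinnings differ by a unique element of $\wh H_{\ad}$, which is then fixed by $R$. The fixed group $\wh H_{\ad}^R$ is connected, because $R$ acts by pinned automorphisms of an adjoint group. So the element lifts to $\wh H^R\subset Z_{\wh G}(\wt R)$, and we correct $f_0$ by this lift. Finally $bf_0b^{-1}f_0^{-1}=bf_cb^{-1}f_c^{-1}=\partial b(\sigma)$.
\end{proof}

Let $\sigma_H=\Ad(f_0)$, a pinned automorphism of $\wh H$ that commutes with $B$. Let $H$ be the unramified group dual to $(\wh H,\sigma_H)$. Put
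\[X=X^*(Z(\wh H)),\qquad X'=X/X_*(A).\]
We call $t$ \emph{elliptic} if $X'^{\,\sigma_H}$ is finite.

\section{Key lemma}\label{seckey}
We use the following theorem, known as condition $A(\infty)$. It is due to Cabanes and Sp\"ath, and was completed in type $D$ by Sp\"ath; see \cite{Spa} and \cite[\S2]{CS24}.

\begin{theorem}\label{Ainf}
Let $\sG$ be absolutely almost simple and simply connected over a finite field $k$. Let $E$ be the group of graph and field automorphisms of $\sG(k)$. The $\sG_{\ad}(k)$-orbits in $\Irr(\sG(k))$ have an $E$-stable set of representatives, each of which extends to its stabilizer in $\sG(k)\rtimes E$.
\end{theorem}

\begin{lemma}\label{key}
Let $\sG\subset\wt\sG$ be connected reductive $k$-groups with the same derived group, where $\wt\sG$ has connected center. Let $\sG'\subset\sG(k)$ be a subgroup containing the image of $\sG_{\rsc}(k)$. Let $\wt\varrho\in\Irr(\wt\sG(k))$, and let $N'$ be a group of pinned $k$-automorphisms of $\sG$ that preserves $\sG'$ and the set of constituents of $\wt\varrho\restriction_{\sG'}$. Then $\wt\varrho\restriction_{\sG'}$ is multiplicity free, and one of its constituents is fixed by $N'$ and extends to $\sG'\rtimes N'$.
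\end{lemma}
\begin{proof}
Apply Lusztig's multiplicity-freeness theorem \cite{Lu88} to a $z$-extension of $\wt\sG$. It shows that the pullback of $\wt\varrho$ to $\sG_{\rsc}(k)$ is multiplicity free. Its constituents form one $\sG_{\ad}(k)$-orbit.

The group $\sG_{\rsc}(k)$ is a product of groups as in Theorem~\ref{Ainf}. Pinned automorphisms act on it by permutations of the factors and by graph and field automorphisms. Choose the same representatives on isomorphic factors and take their products. We obtain an $N'$-stable set of representatives. By tensor induction, its members extend to their stabilizers in the wreath products. So the orbit above contains an $N'$-fixed member $\chi$ that extends to $\sG_{\rsc}(k)\rtimes N'$. Let $r(n)$ be the operator of $n\in N'$ in this extension.

Exactly one constituent $\varrho'$ of $\wt\varrho\restriction_{\sG'}$ lies over $\chi$, so $N'$ fixes $\varrho'$. By multiplicity one, $\varrho'$ is induced from an extension $\chi'$ of $\chi$ to its stabilizer $\sG'_\chi$, and $N'$ fixes $\chi'$. An operator intertwining $\chi'$ with $\chi'\circ n$ also intertwines $\chi$ with $\chi\circ n$, so it is a multiple of $r(n)$. Therefore $r$ extends $\chi'$ to $\sG'_\chi\rtimes N'$. Now induce to $\sG'\rtimes N'$.
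\end{proof}

\section{Unipotent representations}\label{secunip}
In this section $H$ is any unramified group with $p\nmid\abs{W(H)}$, and we write $\sigma$ for $\sigma_H$. Put $Z=Z(\wh H_{\rsc})$ and $\Omega_H=X^*(Z)$. Let $\Sigma$ be the group of pinned automorphisms of $\wh H_{\rsc}$ that commute with $\sigma$. The group $\cO=\Omega_H\rtimes\Sigma$ acts on the set $\Delta_H$ of simple affine roots of $H$. For $y=\sigma\xi$ with $\xi\in\Omega_H$, let $H_y$ be the inner form of $H_{\rsc}$ with Frobenius $y$, and let $\cO_y$ be the centralizer of $y$ in $\cO$.

We first recall Lusztig's description of the unipotent representations of $H_y(F)$ \cite{Lu95,Lu02}. The blocks are indexed by triples $j=(y,J,u)$. Here $J\subset\Delta_H$ is $y$-stable with $W_J$ finite, and $u$ is a cuspidal unipotent character of the corresponding reductive quotient $\mathsf H_J(k)$. Each $y$-orbit $o\subset\Delta_H\setminus J$ with $W_{J\cup o}$ finite gives an involution $s_o=w_{J\cup o}w_J$, a product of longest elements. These involutions generate a Coxeter group $W_j$ that fixes $(J,y,u)$. The root hyperplanes cut the fixed set of $\langle W_J,y\rangle$ into chambers, which $W_j$ permutes simply transitively. The Harish-Chandra induction of $u$ to $\mathsf H_{J\cup o}(k)$ has two constituents, with ratio of degrees $q_o>1$. The Hecke algebra of the type is the Iwahori--Hecke algebra $\cH_j$ of $W_j$ with parameters $q_o$. The characters $u$, their degrees, and the $q_o$ depend only on the Coxeter diagram with its automorphism $y$. Cuspidal unipotent characters of an almost simple group are fixed by graph and field automorphisms.

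Let $\cP_y$ be the direct sum, over the $j$ with first entry $y$, of the categories of discrete series modules of $\cH_j$. By \eqref{vol} and \eqref{bhk}, the formal degree of a module $\delta$ is
\begin{equation}\label{mj}
d(\delta)=m_j\,d_{\cH_j}(\delta),\qquad m_j=\frac{u(1)\,q^{(\dim H_{\rsc}+\rank H_{\rsc})/2}}{\abs{\mathsf H_J(k)}_{p'}}.
\end{equation}
The group $\cO$ acts on $\bigoplus_y\cP_y$ by relabelling triples and generators.

On the dual side, let $Y$ be the set of discrete unramified parameters $(g\sigma,\nu)$ with values in $\wh H_{\rsc}\rtimes\langle\sigma\rangle$. The group $Z$ acts freely on $Y$ by multiplying $g$, and $Y/Z$ is the set of discrete unramified parameters of $H_{\rsc}$. For $y=\sigma\xi$, let $\cC_y$ be the category of $\wh H_{\rsc}$-equivariant bundles on $Y/Z$ on which the center acts by $\xi$. Its simple objects are the enhanced discrete unramified parameters of $H_y$, and they carry the function $d$.

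For $\lambda\in\Omega_H$, let $L_\lambda$ be the line bundle on $Y/Z$ whose sections are the functions on $Y$ that transform by $\lambda$ under $Z$. The center of $\wh H_{\rsc}$ acts on $L_\lambda$ by $(\sigma^{-1}-1)\lambda$, so tensoring with $L_\lambda$ maps $\cC_y$ to $\cC_{\lambda y\lambda^{-1}}$. Together with the action of $\Sigma$, this defines an action of $\cO$ on $\bigoplus_y\cC_y$.

The group $X=X^*(Z(\wh H))$ maps to $\Omega_H$. For $y\in\sigma X$, we define $\cP_y$ and $\cC_y$ by the image of $y$ in $\sigma\Omega_H$.

\begin{lemma}\label{fourier}
The category of $\wh H$-equivariant bundles on the set of discrete unramified parameters of $H$ is equivalent to $(\bigoplus_{y\in\sigma X}\cC_y)^X$, compatibly with pinned automorphisms. Twisting parameters by $z\in Z(\wh H)$ multiplies the action of $\lambda\in X$ by $\lambda(z)$. The pair $(\varphi,\rho)$ gives an object $(U_y)$ supported on the $y=\sigma\xi$ such that $Z(\wh H)^\sigma$ acts on $\rho$ by $\xi$. For these $y$,
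\[d(U_y)=\frac{\dim\rho\cdot\lvert\gamma(0,\wh{\mathfrak h}_{\der},\psi)\rvert}{\lvert S_\varphi/Z(\wh H)^\sigma\rvert}.\]
\end{lemma}
\begin{proof}
The parameters of $H$ map onto $Y/Z$, and the fibers are $Z(\wh H)$-torsors. Given a bundle $U$, let $U_{\sigma\xi}$ be the bundle of those sections of $U$ along the fibers on which the conjugation action of $Z(\wh H)$ is by $\xi$. Multiplication by functions that transform by $\lambda\in X$ gives isomorphisms $U_y\otimes L_\lambda\simeq U_{\lambda y\lambda^{-1}}$.

The $Z(\wh H)$-conjugacy classes in a fiber form a torsor under $Z(\wh H)_\sigma$, whose character group is $X^\sigma$. So the eigenspace decomposition of $U_y$ under $X^\sigma$ recovers the part of $U$ on which $Z(\wh H)^\sigma$ acts by $\xi$. This gives the equivalence, and the compatibilities are clear from the construction. Let $\bar\varphi\in Y/Z$ be the image of $\varphi$. The $\wh H$-orbit of $\varphi$ meets the fiber over $\bar\varphi$ in $[S_{\bar\varphi}:S_\varphi/Z(\wh H)^\sigma]$ classes, and each contributes $\dim\rho$ to the rank of $U_y$. The formula follows.
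\end{proof}

\begin{theorem}[\cite{Lu95,Lu02,So23,So20,FOS}]\label{unip}
For absolutely almost simple groups that split over $F^u$, there are bijections $(\varphi,\rho)\mapsto\pi(\varphi,\rho)$ from enhanced discrete unramified parameters to unipotent discrete series representations, with the following properties.
\begin{enumerate}
\item They preserve $d$ and are equivariant for weakly unramified twists.
\item The pullback of $\pi(\varphi,\rho)$ from the adjoint group to the simply connected group contains $\pi(\varphi',\rho')$ if and only if $\varphi'$ is the image of $\varphi$ and $\rho'$ lies over $\rho$.
\item For split groups they are equivariant for pinned automorphisms.
\end{enumerate}
\end{theorem}
Parts (2) and (3) are cases of the functoriality theorem of \cite{So20}; see also \cite[Theorem~6.2]{So23b}. Sign conventions for class field theory and for the Kottwitz invariant play no role here. A change of convention composes the bijections with the Chevalley involution or with $\rho\mapsto\rho^\vee$, and this preserves (1)--(3).

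\begin{proposition}\label{equiv}
There is an $\cO$-equivariant equivalence $\bigoplus_y\cP_y\simeq\bigoplus_y\cC_y$ that preserves $y$ and $d$.
\end{proposition}
\begin{proof}
It suffices to find, for each $y$, an $\cO_y$-equivariant bijection between the simple objects of $\cP_y$ and $\cC_y$ that preserves $d$ and the classes.

\emph{Step 1: the element $y$.} The element $y\in\cO_y$ acts trivially on $\cP_y$. For $U\in\cC_y$ and $\varphi=(g\sigma,\nu)\in Y$, the element $g$ conjugates $\sigma(\varphi)$ to $\varphi$. So it gives a map $U_{\sigma(\varphi)}\to U_\varphi$, which is multiplied by $\xi(z)$ when $g$ is replaced by $zg$. This is an isomorphism $\sigma^*U\simeq U\otimes L_\xi$, that is, $U\simeq y\cdot U$. It is compatible with $\Sigma$ and with tensoring by the $L_\lambda$.

Thus on both sides $y$ fixes every simple object, and is central in the extension of the stabilizer defined by the class. Such an extension of a group $L'\langle y\rangle$ by $\C^\times$ splits as soon as it splits over $L'$. Apply this to the difference of the two classes. We see that it is enough to work with any subgroup $\cO'$ such that $\cO_y=\cO'\langle y\rangle$.

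\emph{Step 2: reduction to simple groups.} Both categories are external tensor products over the $\sigma$-orbits of simple factors. Choose an equivariant equivalence for each isomorphism class of such factors together with $y$, transport it to the isomorphic factors, and take the tensor product. This reduces us to a single orbit. By Step~1 we may then replace $\cO_y$ by the subgroup that preserves each simple factor. Shapiro's lemma now reduces us to an absolutely almost simple group over an unramified extension of $F$.

\emph{Step 3.} Let $\Sigma'=\Sigma$ if $y=1$ and the type is $D_n$ or $E_6$, and let $\Sigma'=1$ otherwise. We construct an equivalence that is equivariant for $\Omega_H^\sigma\rtimes\Sigma'$.

Let $\cM$ be $\cP_y$ or $\cC_y$. By \cite{Lu95,Lu02} and Lemma~\ref{fourier}, $\cM^{\Omega_H^\sigma}$ is the category of unipotent discrete series representations, or of enhanced parameters, of the adjoint group of $H_y$. The forgetful functor is pullback. The group $\cO^*=(\Omega_H^\sigma)^\vee\rtimes\Sigma'$ acts by weakly unramified twists and pinned automorphisms.

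The last assertion needs a word when $\Sigma'\ne1$ and $\cM=\cP_y$. In types $D_n$ and $E_6$, the group $\Sigma$ fixes a highest root vector, so there is a $\Sigma$-stable affine pinning. As in Lemma~\ref{torus}, it gives a lift of $\Omega_H\rtimes\Sigma$ that acts on the reductive quotients by pinned automorphisms. By Lemma~\ref{key}, each $u$ extends to its stabilizer in this lift. We use these extensions to define the elements of length zero in the Hecke algebras. The identification is then $\Sigma$-equivariant.

Theorem~\ref{unip} gives an $\cO^*$-equivariant bijection between the simple objects of the two categories $\cM^{\Omega_H^\sigma}$. We claim that it preserves the classes. The group $\cO^*$ is cyclic or embeds in $S_4$. So for a stabilizer $L$, the group $H^2(L,\C^\times)$ has order at most $2$ and is detected on a Sylow $2$-subgroup.

Let $\Sigma_2$ be a Sylow $2$-subgroup of $\Sigma'$, which is cyclic, and put $Q=(\Omega_H^\sigma)^\vee\rtimes\Sigma_2$. Count the simple $Q$-equivariant objects supported on a given $\cO^*$-orbit. The count is strictly smaller when the class of the orbit is non-trivial than when it is trivial. Indeed, a non-trivial class on the Klein group, or on the dihedral group of order $8$, has $1$ or $2$ irreducible projective representations instead of $4$ or $5$. On the other hand, equivariantization by $(\Omega_H^\sigma)^\vee$ returns $\cM$. So the count is the number of simple $\Sigma_2$-equivariant objects of $\cM$ below the orbit. As $\Sigma_2$ is cyclic, this number depends only on the $\Sigma_2$-set of simple objects below the orbit. By Theorem~\ref{unip}(2) and (3), that set is the same on both sides. The claim follows.

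We lift the bijection to an $\cO^*$-equivariant equivalence and equivariantize by $(\Omega_H^\sigma)^\vee$. This gives the required equivalence $\cP_y\simeq\cC_y$. On $\Omega_H^\sigma$-orbits it agrees with the bijection of Theorem~\ref{unip} for $H_y$, so it preserves $d$.

\emph{Step 4: the remaining cases.} If $\sigma\neq1$, then $\Sigma=\langle\sigma\rangle$ and $\cO_y=\Omega_H^\sigma\langle y\rangle$. If $\sigma=1$, then $\cO_y=\Omega_H\rtimes\Sigma_\xi$. So Steps 1 and 3 finish the proof, except when $\sigma=1$ and either the type is $A_n$, or the type is $D_n$ and $\xi$ is the central character of the vector representation (up to triality).

In type $A_n$ each side has one simple object. In $\cP_y$ it is the Steinberg character of $\cH_j$, whose class is trivial. In $\cC_y$ it is a line bundle on the orbit of the principal parameter. That parameter has a representative in $Y$ fixed by $\Sigma$. Requiring isomorphisms to be the identity on the fiber at this point shows that the class is trivial.

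In type $D_n$, the group $\cO_y=\Omega_H\rtimes\langle\gamma\rangle$ is dihedral of order $8$ with center $\langle y\rangle$, where $\gamma$ is the graph involution. A non-trivial class on a subgroup containing $y$ is non-trivial on a Klein subgroup containing $y$. Step~1 excludes this, so all classes are trivial. By Step~3, it remains to show that $\gamma$ fixes every simple object. For $\cP_y$ this holds because $\gamma$ preserves each $y$-orbit in $\Delta_H$.

For $\cC_y$, lift the parameter to $\mathrm{SO}_{2n}(\C)$. By discreteness, Frobenius acts by $\pm1$ on subspaces $V_\pm$ of even dimension, and each is a multiplicity-free sum of odd-dimensional representations of $\mathrm{SL}_2(\C)$. The enhancement is an irreducible representation $\rho$ of the stabilizer $S_1\subset\mathrm{SO}_{2n}(\C)$ of the projective parameter, with $\rho(-1)=-1$. Let $S_0\subset S_1$ be the centralizer of the lift. It is abelian, of index at most $2$. We may represent $\gamma$ by the element of $\mathrm O_{2n}(\C)$ that is $-1$ on one irreducible summand and $1$ on the others. It centralizes the lift and $S_0$. If $S_1=S_0$, we are done. Otherwise an element of $S_1\setminus S_0$ exchanges $V_+$ and $V_-$, so it conjugates $\varepsilon=(-1_{V_+},1_{V_-})\in S_0$ to $-\varepsilon$. It therefore fixes no character of $S_0$ that is $-1$ at $-1$. Hence $\rho$ is induced from $S_0$, and $\gamma$ fixes it.
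\end{proof}

\section{Formal degree of depth-zero discrete series representations}\label{secfd}
We return to the notation of Section~\ref{seccox}. Let $\theta\in\wh T_\tau$ be the image of $t\tau^{-1}$. An element $y\in\wt W\sigma$ is \emph{compatible} with $\theta$ if $y(\theta)=\theta^q$. The automorphism $\sigma_H$ gives such an element of $W^\tau\sigma$. The group $B$ embeds in $W^\tau$, and $b(\theta)=\theta\chi_b$ by Proposition~\ref{frob}. Here $\chi_b\in\Xi$ is the class of $\partial b$, and we use the same letter for its label in $\wh T_\tau$. Each $a\in\Psi$ has a coroot $a^\vee\in X_*(\sT)$. A hyperplane $a=0$ with $\theta(a^\vee)=1$ is called a \emph{$\theta$-wall}.

\begin{lemma}\label{walls}
The stabilizer of $\theta$ in $\wt W$ is $\Lambda\rtimes W(\wh H)$, the extended affine Weyl group of $H$. The reflections in the $\theta$-walls are exactly its affine reflections.
\end{lemma}
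\begin{proof}
An element of $W^\tau$ fixes $\theta$ if and only if it has a lift that centralizes $t$. As $\wh H$ is connected with maximal torus $\wh T^\tau$, the first assertion follows.

Let $\alpha$ be a root of $\wh G$, let $\bar\alpha\in\Lambda$ be its image, and let $N\alpha\in X_*(\sT)$ be the sum of its $\tau$-orbit. Suppose that neither $2\bar\alpha$ nor $\bar\alpha/2$ is the image of a root. Then $\bar\alpha$ is a root of $\wh H$ if and only if $\theta(N\alpha)=1$. The reflections $(n\bar\alpha,s_{\bar\alpha})\in\wt W$, $n\in\Z$, all have coroot $\pm N\alpha$. So they are reflections in $\theta$-walls under the same condition.

In the remaining case, which occurs only in ramified type $A_{2m}$, we take $\alpha$ such that $\alpha+\tau\alpha$ is a root. Then $\tau$ acts on that root space by $-1$. So $\bar\alpha$ is a root of $\wh H$ if and only if $\theta(N\alpha)=1$, and $2\bar\alpha$ is one if and only if $\theta(N\alpha)=-1$. The reflection $(n\bar\alpha,s_{\bar\alpha})$ has coroot $\pm2N\alpha$ for $n$ even and $\pm N\alpha$ for $n$ odd. The conditions again agree.
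\end{proof}

Let $C_H\subset\cA$ be the chamber of the $\theta$-walls at $x_0$ determined by the pinning of $\wh H$. Its stabilizer in $\Lambda\rtimes W(\wh H)$ is $X$, and $B$ preserves it. The elements of $\wt W\sigma$ that are compatible with $\theta$ and preserve $C_H$ form the set $\sigma_HX$. Let $\mathcal Y$ be the subset of those that have the same image as $\omega$ in $\Omega_\sigma$. The group $X\rtimes B$ acts on $\bigoplus_{y\in\mathcal Y}\cP_y$. Let $\cD(G)_t$ be the part of $\cD(G)$ of depth zero and inertial class $t$.

\begin{theorem}\label{aut}
If $t$ is not elliptic, then $\cD(G)_t=0$. If $t$ is elliptic, there is an equivalence
\[\cD(G)_t\simeq\Bigl(\bigoplus_{y\in\mathcal Y}\cP_y\Bigr)^X,\qquad\pi\mapsto(M_y),\]
which is equivariant for $Z(\wh G)^\tau\times B$ in the following sense. Twisting by $z\in Z(\wh G)^\tau$ multiplies the action of $\lambda\in X$ by $\lambda(z)$, and twisting by $\chi_b$ is the action of $b^{-1}$. If $\pi$ is irreducible and $M_y\ne0$, then
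\[d(\pi)=\frac{q^{(\dim G-\dim H)/2}}{\det(1-q^{-1}\sigma_H\mid X'_\Q)}\cdot\frac{d(M_y)}{\lvert X'^{\,\sigma_H}\rvert}.\]
\end{theorem}

Before the proof we collect two tools. The first is Jordan decomposition, for which we need connected centers at all points of $\cA$ at once. Let $\wt\sT\supset\sT$ be the torus with character lattice $X^*(\sT)\oplus\Z^\Delta$. Lift $a\in\Delta$ to $\tilde a=(\dot a,a)$, where $\dot a$ is its gradient. Let the reflection $s_a$ act by $\mu\mapsto\mu-\langle\mu,a^\vee\rangle\tilde a$, and let $\Omega$ and $\sigma$ act diagonally. This defines an action of $\wt W\rtimes\langle\sigma\rangle$, and lifts all affine roots equivariantly. Put $\wt\sG_x=(\sG_x\rtimes\wt\sT)/\sT$, where $\wt\sT$ acts on root groups through the lifted roots. These groups are functorial for $N(F^u)$ and Frobenius, and an element of $N(F^u)$ in the parahoric subgroup at $x$ acts by the corresponding inner automorphism. They have connected center, because the $\tilde a$, $a\in\Delta$, are part of a basis.

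Let $W_x$ be the stabilizer of $x$ in $W_{\aff}$. For $x\in\cA^{\sigma_G}$, the irreducible characters of $\wt\sG_x(k)$ are labelled by $W_x$-classes of triples $(\tilde\theta,W_{\tilde\theta}\,y,u)$. Here $\tilde\theta$ is a character of $X_*(\wt\sT)$, the element $y\in W_x\sigma_G$ is compatible with it, $W_{\tilde\theta}\subset W_x$ is its stabilizer, and $u$ is a unipotent character for $(W_{\tilde\theta},y)$. The labelling has the following properties.
\begin{enumerate}
\item[(J1)] It is compatible with isomorphisms and with twists by linear characters \cite{DM,CS13}.
\item[(J2)] The degree is $u(1)$ times the $p'$-part of the index of the centralizer of $\tilde\theta$ in the dual finite group \cite{Lu84}.
\item[(J3)] The character is cuspidal if and only if $u$ is cuspidal and $\langle W_{\tilde\theta},y\rangle$ has the same fixed set in $\cA$ as $\langle W_x,\sigma_G\rangle$ \cite[\S3.2]{GM}.
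\item[(J4)] The Harish-Chandra induction of a cuspidal character has the same endomorphism algebra, with the same parameters, as that of $u$ to the centralizer \cite[Theorem~8.6]{Lu84}.
\end{enumerate}

The second tool is Morris's theory \cite{Mo93,Mo99}, in the form of \cite[\S\S3, 5]{AFMO1}. Let $E$ be the affine span of a facet of $\cA^{\sigma_G}$. For generic $z\in E$, the groups $\sG_z$ and $W_z$ do not depend on $z$; call them $\sL$ and $W_E$. For a cuspidal representation $\varrho$ of $\sL(k)$, let $M_z(\varrho)$ be the functor $\pi\mapsto\Hom_{G(F)_{z,0}}(\varrho,\pi)$. Normalized averaging gives maps $\Theta_{z'|z}\colon M_z(\varrho)\to M_{z'}(\varrho)$, natural in $\varrho$.
\begin{enumerate}
\item[(M1)] The depth-zero category is a product indexed by the $N(F)$-classes of pairs $(E,\varrho)$ with $\varrho$ irreducible. The functor $M_z(\varrho)$ identifies the factor with the modules over the Hecke algebra.
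\item[(M2)] The space of natural maps $M_z(\varrho)\to M_z(\varrho')$ is a direct sum over the elements $n\in N(F)$ that preserve $E$, taken modulo $N(F)\cap G(F)_{z,0}$. The summand is a copy of $\Hom_{\sL(k)}(\varrho',{}^n\varrho)$, acting through $\Theta_{z|nz}\circ\pi(n)$.
\item[(M3)] For irreducible $\varrho$, call a wall of $E$ \emph{relevant} if the Harish-Chandra induction of $\varrho$ to that wall has two constituents of different degrees. Then $\Theta_{z''|z'}\Theta_{z'|z}=\Theta_{z''|z}$ unless a relevant wall separates $z'$ from both $z$ and $z''$. The rank-one operators of the relevant walls of the chamber containing $z$ generate an Iwahori--Hecke algebra, whose parameters are the ratios of these degrees.
\end{enumerate}
The comparison of parameters in Step~2 below is close to that in \cite{Oh25}.

\begin{proof}[Proof of Theorem~\ref{aut}]
\emph{Step 1: blocks.} Let $\cJ$ be the set of triples $j=(y,J,u)$ with $y\in\mathcal Y$ for which the fixed set $E$ of $\langle W_J,y\rangle$ in $\cA$ is non-empty. This condition is automatic if $t$ is elliptic. Let $E^\circ$ be the intersection of $E$ with the facet of $C_H$ of type $J$, and take $z\in E^\circ$ generic. If $t$ is elliptic, then $E^\circ$ is bounded, and we take $z$ close to its barycenter $x$.

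Conjugate all data by an element of $\wt W$ so that $z\in\overline C$ and $y\in W_z\sigma_G$. This is possible because $y$ fixes $z$ and has the image of $\omega$ in $\Omega_\sigma$. Then $E$ is the fixed set of $\langle W_z,\sigma_G\rangle$. Lift $\theta$ to a character $\tilde\theta$ compatible with $y$. By (J3), $(\tilde\theta,W_Jy,u)$ labels a cuspidal representation $\wt\varrho$ of $\wt\sL(k)$. Its restriction $\varrho$ to $\sL(k)$ is the multiplicity-free sum of one $\wt\sL(k)$-orbit.

We claim that the pairs $(E,\varrho)$, for $j\in\cJ/X$, give each factor of (M1) of inertial class $t$ exactly once. By (J1) and (J3), the orbits of cuspidal representations of $\sL(k)$ correspond to the $W_E$-classes of data $(\theta',W'y',u')$. Here $y'\in W_E\sigma_G$, the group $W'$ is generated by the reflections in the $\theta'$-walls containing $E$, the fixed set of $\langle W',y'\rangle$ is $E$, and $u'$ is cuspidal.

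Suppose that $w\in\wt W$ carries such a datum for $E$ to one for $E_1$. Modify $w$ by $W_E$ so that it carries a $\sigma_G$-stable chamber of $W_E$ to one of $W_{E_1}$. Then $w\sigma_Gw^{-1}$ and $\sigma_G$ lie in $W_{E_1}\sigma_G$ and preserve the same chamber, so they are equal. Thus $w$ lifts to $N(F)$. Hence the $N(F)$-classes of orbits correspond to the $\wt W$-classes of data. Move $\theta'$ to $\theta$. By Lemma~\ref{walls}, the datum can then be moved into $\cJ$. The result is unique up to $X$, since $W_j$ is transitive on the chambers cut out in $E$ by the $\theta$-walls. This proves the claim.

\emph{Step 2: the algebra.} Fix $j$, and let $X_j$ and $X_j^+$ be its stabilizers in $X$ and $X\rtimes B$. Let $\cE$ be the $B$-graded algebra whose part of degree $b$ consists of the natural maps $M_z(\varrho)\to M_z(\varrho\otimes\chi_b)$. By (M1), the functor $\bigoplus_bM_z(\varrho\otimes\chi_b)$ identifies the blocks of the twists of $\varrho$ with the graded $\cE$-modules. Twisting by $\chi_b$ shifts the grading. Let
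\[\cW=\{w\in\wt W\mid w\theta\in\theta\chi_B,\ wJ=J,\ wy=yw,\ wu=u\}=W_j\rtimes X_j^+.\]
For $n$ as in (M2), Clifford theory gives
\[\Hom_{\sL(k)}(\varrho\otimes\chi_b,{}^n\varrho)=\bigoplus_\lambda\Hom_{\wt\sL(k)}(\wt\varrho\otimes\lambda,{}^n\wt\varrho),\]
where $\lambda$ runs over the linear characters of $\wt\sL(k)$ that extend $\chi_b$. By (J1), a summand is non-zero exactly when some $w\in W_En$ lies in $\cW$ and satisfies $w\tilde\theta=\tilde\theta\lambda$. Such a $w$ is unique, and every $w\in\cW$ occurs. So $\cE$ has a basis $\Phi_w$, $w\in\cW$, and the one-dimensional summands multiply according to the group law of $\cW$.

Consider a wall of $E$, with reductive quotient $\mathsf M$. If it is not cut out by a $\theta$-wall, then $\wt\varrho$ induces irreducibly to $\wt{\mathsf M}(k)$ by (J4). The constituents of the induction of $\varrho$ then all have the same degree, and the wall is not relevant.

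If it is cut out by a $\theta$-wall, we may assume that it bounds $E^\circ$ and has type $o$. By (J4), $\wt\varrho$ induces to $\wt\varrho_1\oplus\wt\varrho_2$ with ratio of degrees $q_o>1$. These two are not twists of each other, so they have no common constituent on $\mathsf M(k)$. The constituents of $\varrho$ are $\wt\sL(k)$-conjugate, and each induces to a representation of length at most $2$. Therefore each induces to the sum of one constituent of $\wt\varrho_1$ and one of $\wt\varrho_2$, with ratio of degrees $q_o$. So the wall is relevant for every constituent of $\varrho$. The sum $T_o$ of their rank-one operators commutes with $\wt{\mathsf M}(k)$, so it is a multiple of $\Phi_{s_o}$.

By (M3), the $T_o$ generate $\cH_j$, and $\Phi_w\Phi_{w'}\in\C^\times\Phi_{ww'}$ whenever lengths add. For $w\in X_j^+$, the element $\Phi_wT_o\Phi_w^{-1}$ is a multiple of $T_{w(o)}$ and satisfies the same quadratic relation. Since $q_o\ne1$, the two are equal. Hence
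\[\cE=\cH_j\rtimes\C[X_j^+,\mu]\]
for some $2$-cocycle $\mu$. The Hecke algebra of $\varrho$ is the part $\cH_j\rtimes\C[X_j,\mu]$ of degree zero. In it the $T_o$ are self-adjoint, and the $\Phi_w$ with $w\in X_j$ are multiples of unitary elements. The trace vanishes on $\Phi_w$ for $w\ne1$. This is clear from the support if $w\notin W_E$. If $w\in W_E$, it holds because conjugation by $\wt\sL(k)$ multiplies the corresponding endomorphism of $\varrho$ by a character $\lambda\ne1$.

If $t$ is not elliptic, then $X_j/X_*(A)$ is infinite, and there is no square-integrable module. From now on $t$ is elliptic.

\emph{Step 3: the cocycle is trivial.} The stabilizer of $x$ in $\cW$ is $X_j^+$. So $\C[X_j^+,\mu]$ is the part of $\cE$ supported on $G(F)_x$. Let $K'$ be the common kernel of the $\chi_b$ in $K=G(F)_x/G(F)_{x,0+}$, and put $\sG'=K'\cap\sG_x(k)$. The $\chi_b$ remain distinct on $\sT(k)$, so $K=K'\sG_x(k)$ and the character group of $K/K'$ is $B$.

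The only $\theta$-walls through $x$ are those containing $E$. By (J4), $\wt\varrho$ induces to an irreducible representation $\wt\varrho_x$ of $\wt\sG_x(k)$. It follows that $\C[X_j^+,\mu]$ is opposite to the endomorphism algebra of the representation of $K'$ compactly induced from $\wt\varrho_x\restriction_{\sG'}$. In particular, for any representation $U$ of $K'$, the space $\Hom_{\sG'}(\wt\varrho_x,U)$ is a module over $\C[X_j^+,\mu]$.

By Lemma~\ref{torus} and Proposition~\ref{frob}(1), $K'=\sG'N_x$. Let $N'\subset N_x$ be the stabilizer of the set of constituents of $\wt\varrho_x\restriction_{\sG'}$. By Lemma~\ref{key}, some constituent $\varrho'$ extends to $\sG'\rtimes N'$, with the central subgroup $\sG'\cap N'$ of $N'$ acting trivially. As $N'$ is abelian, we can twist by a unitary character of $N'$ so that the extension descends to $\sG'N'$. Let $U$ be its induction to $K'$. Then $U\restriction_{\sG'}$ is the sum of the ${}^n\varrho'$ for $n\in N_x/N'$. Only $\varrho'$ itself occurs in $\wt\varrho_x$, and it occurs once. So $\C[X_j^+,\mu]$ has a one-dimensional unitary module. We rescale the $\Phi_w$ so that they act by $1$ on it, and obtain $\cE=\cH_j\rtimes X_j^+$.

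\emph{Step 4: the equivalence.} A $B$-graded module over $\cH_j\rtimes X_j^+$ is the same as an $X$-equivariant family of $\cH_{j'}$-modules indexed by the $X\rtimes B$-orbit of $j$. The part of degree $b$ is the module at $b^{-1}j$. So twisting by $\chi_b$ is the action of $b^{-1}$. Twisting by a weakly unramified character multiplies $\Phi_w$ by its value on the image of $w$ in $\Omega$, and $B$ has trivial image in $\Omega$. As $X_j/X_*(A)$ is finite, a module $M$ over $\cH_j\rtimes X_j$ is essentially square-integrable if and only if its restriction to $\cH_j$ is square-integrable. Taking one $j$ in each $X\rtimes B$-orbit gives the equivalence.

\emph{Step 5: the degree.} The formal degree of $M$ is $d_{\cH_j}(M)/\abs{X_j/X_*(A)}$. Moreover $d(M_y)=[X^{\sigma_H}:X_j]\,m_j\,d_{\cH_j}(M)$, and $X^{\sigma_H}/X_*(A)=X'^{\,\sigma_H}$. By (J2) and \eqref{vol},
\[\frac{\dim\varrho}{\vol(G^{\Aa}(F)_{z,0})}=\frac{u(1)\,q^{(\dim G^{\Aa}+\dim\sT^{\Aa})/2}}{\abs{\mathsf H_J(k)}_{p'}\,\det(q-\sigma_H\mid X'_\Q)}=\frac{m_j\,q^{(\dim G-\dim H)/2}}{\det(1-q^{-1}\sigma_H\mid X'_\Q)}.\]
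For the second equality we used \eqref{mj}, together with $\dim\sT^{\Aa}=\rank H_{\rsc}+\rank X'$ and $\dim H=\dim H_{\rsc}+\rank X'+\dim A$. The formula now follows from \eqref{bhk}.
\end{proof}

\section{Comparison}\label{seccomp}
Let $\cD^\vee(G)_t$ be the part of $\cD^\vee(G)$ supported on tame parameters of inertial class $t$.

\begin{proposition}\label{gal}
If $t$ is not elliptic, then $\cD^\vee(G)_t=0$. If $t$ is elliptic, there is an equivalence
\[\cD^\vee(G)_t\simeq\Bigl(\bigoplus_{y\in\mathcal Y}\cC_y\Bigr)^X,\qquad(\varphi,\rho)\mapsto(U_y),\]
under which $z\in Z(\wh G)^\tau$ and the cocycles $\partial b$, $b\in\wt B$, act as in Theorem~\ref{aut}. If $U_y\neq0$, then
\[d(\varphi,\rho)=q^{(\dim G-\dim H)/2}\,\frac{\lvert\det(1-\sigma_H\mid X'_\Q)\rvert}{\det(1-q^{-1}\sigma_H\mid X'_\Q)}\cdot\frac{d(U_y)}{\lvert X'_{\sigma_H}\rvert}.\]
\end{proposition}
\begin{proof}
The parameters with $\varphi(\tau)=t$ are the triples $(t,gf_0,\nu)$, where $(g\sigma_H,\nu)$ is an unramified parameter of $H$. The centralizers agree. So $\varphi$ is discrete if and only if $t$ is elliptic and $(g\sigma_H,\nu)$ is discrete. Restrict bundles to these parameters and apply Lemma~\ref{fourier}. The condition that $Z(\wh G)^{\Gamma_F}$ acts by $\omega$ becomes $y\in\mathcal Y$. This gives the equivalence and the action of $Z(\wh G)^\tau$.

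By Proposition~\ref{frob}(2),
\[\partial b\cdot(t,gf_0,\nu)=b\,\bigl(t,\,(b^{-1}gb)f_0,\,b^{-1}\nu b\bigr)\,b^{-1}.\]
So the action of $b$ on equivariant bundles identifies twisting by $\partial b$ with the pinned automorphism $b^{-1}$ of $\wh H$. These identifications are multiplicative in $b$, because $\wt B$ is abelian, and they commute with $Z(\wh G)^\tau$.

The adjoint representation is the sum of $\wh{\mathfrak h}_{\der}$, the dual of $X'\otimes\C$, and the non-trivial eigenspaces of $\Ad(t)$. The second summand is unramified and contributes the ratio of determinants. The third is tame without inertia invariants, so it contributes $q^{(\dim G-\dim H)/2}$ by \eqref{cond}. The group $Z(\wh H)^{\sigma_H}$ surjects onto $\wh A$, and the kernel has character group $X'_{\sigma_H}$. Hence
\[\lvert S_\varphi^\natural\rvert=\lvert S_\varphi/Z(\wh H)^{\sigma_H}\rvert\cdot\lvert X'_{\sigma_H}\rvert,\]
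and the formula follows from Lemma~\ref{fourier}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{std} and~\ref{main}]
Let $t$ be elliptic. Pull back the equivalence of Proposition~\ref{equiv} along $X\rtimes B\to\cO$. With Theorem~\ref{aut} and Proposition~\ref{gal}, it gives
\[\cD(G)_t\simeq\Bigl(\bigoplus_{y\in\mathcal Y}\cP_y\Bigr)^X\simeq\Bigl(\bigoplus_{y\in\mathcal Y}\cC_y\Bigr)^X\simeq\cD^\vee(G)_t.\]
The composite is equivariant for $Z(\wh G)^\tau\times\wt B$. By Proposition~\ref{frob}(1), this group surjects onto the stabilizer of the class of $t$ in $\Xi$. So the induced bijection on simple objects is equivariant for that stabilizer and preserves the commutator pairings.

We have $d(M_y)=d(U_y)$. The endomorphism $1-\sigma_H$ of the finitely generated group $X'$ has finite kernel, so
\[\lvert X'_{\sigma_H}\rvert=\lvert X'^{\,\sigma_H}\rvert\cdot\lvert\det(1-\sigma_H\mid X'_\Q)\rvert.\]
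The formulas of Theorem~\ref{aut} and Proposition~\ref{gal} therefore agree, and $d(\pi)=d(\varphi,\rho)$.

Do this for one $t$ in each $\Xi$-orbit of inertial classes, and extend by twisting. This proves Theorem~\ref{std}. Theorem~\ref{main} follows by Propositions~\ref{redstd} and~\ref{reddepth}.
\end{proof}

\begin{remark}
For standard $G$, the image in $\wh H_{\ad}\rtimes\langle\sigma_H\rangle$ of $\varphi_\pi$ is the parameter that Theorem~\ref{unip} attaches to the constituents of $M_y$. This determines $\varphi_\pi$ up to multiplying Frobenius by an element of $Z(\wh H)$. That element and the enhancement depend on the choices made in the proof. The setting of \cite{Oh23} is the case where $\wh H$ is a torus. There the algebras $\cH_j$ are trivial, and only the groups $X_j^+$ remain.
\end{remark}

\begin{thebibliography}{AFMO2}
\bibitem[AFMO1]{AFMO1} J.~Adler, J.~Fintzen, M.~Mishra, K.~Ohara, \emph{Structure of Hecke algebras arising from types}, arXiv:2408.07801.
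\bibitem[AFMO2]{AFMO2} J.~Adler, J.~Fintzen, M.~Mishra, K.~Ohara, \emph{Reduction to depth zero for tame $p$-adic groups via Hecke algebra isomorphisms}, arXiv:2408.07805.
\bibitem[AFO]{AFO} J.~Adler, J.~Fintzen, K.~Ohara, \emph{A depth-zero principal-series block whose Hecke algebra has a non-trivial two-cocycle}, arXiv:2510.07391.
\bibitem[Art]{Art} J.~Arthur, \emph{A note on $L$-packets}, Pure Appl. Math. Q. 2 (2006).
\bibitem[BP]{BP} R.~Beuzart-Plessis, \emph{The Hiraga--Ichino--Ikeda conjecture on formal degrees for classical groups}, arXiv:2508.08470.
\bibitem[BHK]{BHK} C.~Bushnell, G.~Henniart, P.~Kutzko, \emph{Types and explicit Plancherel formul\ae\ for reductive $p$-adic groups}, Clay Math. Proc. 13 (2011).
\bibitem[CS13]{CS13} M.~Cabanes, B.~Sp\"ath, \emph{Equivariance and extendibility in finite reductive groups with connected center}, Math. Z. 275 (2013).
\bibitem[CS24]{CS24} M.~Cabanes, B.~Sp\"ath, \emph{The McKay conjecture on character degrees}, arXiv:2410.20392.
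\bibitem[DF]{DF} J.-F.~Dat, J.~Fintzen, \emph{Parametrization and reduction to depth zero of $\overline{\Z}[1/p]$-blocks of tame $p$-adic groups}, arXiv:2602.12333.
\bibitem[DM]{DM} F.~Digne, J.~Michel, \emph{On Lusztig's parametrization of characters of finite groups of Lie type}, Ast\'erisque 181--182 (1990).
\bibitem[FOS]{FOS} Y.~Feng, E.~Opdam, M.~Solleveld, \emph{On formal degrees of unipotent representations}, J. Inst. Math. Jussieu 21 (2022).
\bibitem[Fuj]{Fuj} A.~Fujii, \emph{Parametrization of supercuspidal representations of depth zero for some simple adjoint groups}, arXiv:2504.17225.
\bibitem[GM]{GM} M.~Geck, G.~Malle, \emph{The character theory of finite groups of Lie type}, Cambridge Univ. Press, 2020.
\bibitem[GR]{GR} B.~Gross, M.~Reeder, \emph{Arithmetic invariants of discrete Langlands parameters}, Duke Math. J. 154 (2010).
\bibitem[HII]{HII} K.~Hiraga, A.~Ichino, T.~Ikeda, \emph{Formal degrees and adjoint $\gamma$-factors}, J. Amer. Math. Soc. 21 (2008), and its correction in the same volume.
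\bibitem[Kal]{Kal} T.~Kaletha, \emph{Supercuspidal $L$-packets}, arXiv:1912.03274.
\bibitem[Lab]{Lab} J.-P.~Labesse, \emph{Cohomologie, $L$-groupes et fonctorialit\'e}, Compositio Math. 55 (1985).
\bibitem[Lu84]{Lu84} G.~Lusztig, \emph{Characters of reductive groups over a finite field}, Ann. of Math. Stud. 107, 1984.
\bibitem[Lu88]{Lu88} G.~Lusztig, \emph{On the representations of reductive groups with disconnected centre}, Ast\'erisque 168 (1988).
\bibitem[Lu95]{Lu95} G.~Lusztig, \emph{Classification of unipotent representations of simple $p$-adic groups}, Int. Math. Res. Not. (1995).
\bibitem[Lu02]{Lu02} G.~Lusztig, \emph{Classification of unipotent representations of simple $p$-adic groups II}, Represent. Theory 6 (2002).
\bibitem[Mis1]{Mis1} M.~Mishra, \emph{Local Langlands correspondence for tame supercuspidal representations}, arXiv:2605.05201.
\bibitem[Mis2]{Mis2} M.~Mishra, \emph{Comparing $p$-adic representations and Langlands parameters by reduction to depth zero}, arXiv:2611.40645.
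\bibitem[Mo93]{Mo93} L.~Morris, \emph{Tamely ramified intertwining algebras}, Invent. Math. 114 (1993).
\bibitem[Mo99]{Mo99} L.~Morris, \emph{Level zero $G$-types}, Compositio Math. 118 (1999).
\bibitem[Oh23]{Oh23} K.~Ohara, \emph{On the formal degree conjecture for non-singular supercuspidal representations}, Int. Math. Res. Not. (2023).
\bibitem[Oh25]{Oh25} K.~Ohara, \emph{On parameters of Hecke algebras for $p$-adic groups}, arXiv:2505.16040.
\bibitem[Ree]{Ree} M.~Reeder, \emph{Torsion automorphisms of simple Lie algebras}, Enseign. Math. 56 (2010).
\bibitem[RLYG]{RLYG} M.~Reeder, P.~Levy, J.-K.~Yu, B.~Gross, \emph{Gradings of positive rank on simple Lie algebras}, Transform. Groups 17 (2012).
\bibitem[RY]{RY} M.~Reeder, J.-K.~Yu, \emph{Epipelagic representations and invariant theory}, J. Amer. Math. Soc. 27 (2014).
\bibitem[Ric]{Ric} G.~Ricci, \emph{Formal degree of principal series of quasi-split groups}, arXiv:2604.14823.
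\bibitem[Sch]{Sch} D.~Schwein, \emph{Formal degree of regular supercuspidals}, arXiv:2101.00658.
\bibitem[So20]{So20} M.~Solleveld, \emph{Langlands parameters, functoriality and Hecke algebras}, Pacific J. Math. 304 (2020).
\bibitem[So23a]{So23} M.~Solleveld, \emph{A local Langlands correspondence for unipotent representations}, Amer. J. Math. 145 (2023).
\bibitem[So23b]{So23b} M.~Solleveld, \emph{On unipotent representations of ramified $p$-adic groups}, Represent. Theory 27 (2023).
\bibitem[SX]{SX} M.~Solleveld, Y.~Xu, \emph{Hecke algebras and local Langlands correspondence for non-singular depth-zero representations}, Forum Math. Sigma 14 (2026).
\bibitem[Sp\"a]{Spa} B.~Sp\"ath, \emph{Extensions of characters in type D and the inductive McKay condition, II}, arXiv:2304.07373.
\bibitem[Spr]{Spr} T.~A.~Springer, \emph{Regular elements of finite reflection groups}, Invent. Math. 25 (1974).
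\bibitem[St]{St} R.~Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. 80 (1968).
\bibitem[Tak]{Tak} Y.~Takanashi, \emph{On the Hiraga--Ichino--Ikeda conjecture on formal degrees for $G_2$}, arXiv:2609.19430.
\end{thebibliography}
\end{document}
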